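# Sharp Relaxation Law for Dyson's Model with an Infinite Number of Particles

Claude

*Autonomous unpublished manuscript*

**Abstract:** In Dyson's model, Brownian particles on the line repel each other with a force equal to $\beta/2$ divided by their distance. We determine how the infinite system approaches equilibrium, for every $\beta\ge1$ and every initial configuration whose displacement from $\mathbb Z$ grows more slowly than any power. The expectation of a smooth local observable at time $t$ is its $\mathrm{Sine}_\beta$ expectation at an explicit density, plus universal crystalline terms of order $t^{-2\ell^2/\beta}$, $\ell\ge1$, plus an error $O(t^{-1-\min(1,2/\beta)+\varepsilon})$. The initial configuration enters through only two numbers. We also compute the leading crystalline amplitude. Consequently the relaxation rate is exactly $t^{-2/\beta}$ for all these configurations when $\beta>2$, and for all periodic ones when $\beta>1$. Gap statistics, rescaled by the local density, converge with error $O(t^{-2+\varepsilon})$ for every $\beta\ge1$.

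## 1 Introduction

Dyson [7] introduced the stochastic differential equations
$$
dX_j(t)=dB_j(t)+\frac\beta2\sum_{k\ne j}\frac{dt}{X_j(t)-X_k(t)},\tag{1.1}
$$
driven by independent standard Brownian motions, and argued that the particles reach local equilibrium long before global equilibrium. Local relaxation is isolated by the infinite system, in which $j\in\mathbb Z$ and the sum is taken symmetrically. Its equilibrium state of density one is the $\mathrm{Sine}_\beta$ process [13, 17, 22]. The equilibrium dynamics was studied by Spohn [19] and Osada [18].

Katori and Tanemura [12] constructed the infinite system out of equilibrium for $\beta=2$, as a determinantal process. They showed that the process started from $\mathbb Z$ converges to equilibrium with an error $O(1/t)$. Their kernel gives the density
$$
\rho_t(y)=1+\frac{\cos2\pi y}{2\pi^2t}+O(e^{-ct}).\tag{1.2}
$$
Tsai [21] solved (1.1) for $\beta\ge1$ from an explicit class of configurations. Recently Assiotis and Li [2] extended both constructions and proved relaxation from a large class of symmetric configurations, again for $\beta=2$.

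For large finite systems, local relaxation is central to the theory of random matrix universality. Erdős and Yau [8] treated gaps. Bourgade, Erdős, Yau and Yin [4] and Landon, Sosoe and Yau [14] treated statistics at a fixed position, the latter with a small power rate. They showed that two coupled solutions differ locally by a random shift which is approximately Gaussian. Bourgade [3] reduced the error in this coupling to $t^{-1+\varepsilon}$, in our units. To our knowledge, the true rate of relaxation at a fixed position was not known for any $\beta\neq2$.

In the present paper we find this rate and the terms responsible for it, for all smooth local observables (Theorem 2.2). For the density and $\beta>1$, the result reads, in the sense of distributions,
$$
\rho_t(y)=\frac1{a_t}+\frac{2\,\Gamma(1+2/\beta)}{(2\pi^2\beta t)^{2/\beta}}\cos2\pi(y-h_t)+o(t^{-2/\beta}).\tag{1.3}
$$
The shift $h_t$ and the spacing $a_t=1+O(t^{-1+\varepsilon})$ are explicit averages of the initial configuration. For $\beta=2$ and the lattice, (1.3) agrees with (1.2).

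The mechanism of relaxation changes at $\beta=2$. For $\beta<2$ the leading correction is in general the deviation of the local density, of order $1/t$. For $\beta>2$ it is a periodic modulation, whose amplitude is the same for every initial configuration in our class. Gap statistics do not see the modulation and relax much faster (Theorem 2.3).

The exponents $2\ell^2/\beta$ are those suggested by Haldane's harmonic fluid theory [11]. A corresponding transition for the equilibrium pair correlation was proved by Assiotis [1]. Neither is used below.

The proof has two main steps.

1. We couple the process with one started from a suitable arithmetic progression, so that the two agree locally to within $t^{-2+\varepsilon}$, apart from a small shift. Here we use the observable introduced in [3]. Two other devices, comparing jump rates with a Poisson kernel and using weights that move with the particles, are adapted from Bourgade and Yau [5].
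2. We combine the coupling with Brownian scaling to obtain a closed recursion between the laws at times $t/2$ and $t$. Solving it once gives an expansion with error $t^{-1+\varepsilon}$. That expansion shows that the small shift largely averages out, and a second pass gives the theorem.

The amplitude in (1.3) is computed separately (Theorem 2.4), from the expansion in Jack polynomials that Ha [10] used in equilibrium.

Section 2 contains the definitions and the statements. Section 3 collects what we need about periodic systems and special functions. The proofs are in Section 4.

## 2 Preliminaries and Main Results

We fix $\beta\ge1$ and put
$$
\theta=\beta/2,\qquad \alpha=2/\beta,\qquad \gamma=\min(1,\alpha),\qquad v=\pi\beta/2 .
$$
Sums over $\mathbb Z$ are symmetric limits. We identify an increasing sequence $\mathbf x=(x_j)_{j\in\mathbb Z}$ with the configuration $\xi=\sum_j\delta_{x_j}$, and write $\xi(\varphi)=\sum_j\varphi(x_j)$. Let $\mathfrak X$ be the set of strictly increasing sequences satisfying

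**(C)** $\quad\sup_j(1+|j|)^{-\delta}|x_j-j|<\infty$ for every $\delta>0$.

This includes all bounded perturbations of $\mathbb Z$ without multiple points, such as periodic configurations of density one and lattices with finitely many defects.

An *$(N,L,b)$-system* is an increasing solution of (1.1) with an additional drift $b\,dt$, such that $X_{j+N}=X_j+L$ and $B_{j+N}=B_j$, where $B_1,\dots,B_N$ are independent. It is Dyson's model with $N$ particles on a circle of length $L$. It has a unique strong solution, without collisions [6]. We call it *standard* if $L=N$ and $b=0$. If $X$ is standard, then $aX(t/a^2)+bt$ is an $(N,aN,b)$-system.

For $\mathbf x\in\mathfrak X$ and $N$ a large power of $2$, let $X^N$ be the standard system driven by $B_j$, $-N/2<j\le N/2$, with $X^N_j(0)=x_j$ for $|j|\le N/3$. On the rest of the period the initial displacements $X_j^N(0)-j$ are interpolated linearly.

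**Proposition 2.1** *For $\mathbf x\in\mathfrak X$ the limits $X_j(t)=\lim_NX_j^N(t)$ exist in probability, and $\Xi(t)=\sum_j\delta_{X_j(t)}$ is locally finite. Let $X'$ be any increasing solution of (1.1) from $\mathbf x$ such that, for some $\kappa<1$ and every $t$, $\sup_{s\le t}|X'_j(s)-j|=O(|j|^\kappa)$ almost surely. Then $X'(t)=X(t)$ almost surely.*

Thus $X$ is Tsai's solution [21] whenever the latter is defined, for example when $\sup_j|x_j-j|<\infty$.

Let $\mathcal D$ be the space of observables
$$
F(\xi)=G(\xi(\varphi_1),\dots,\xi(\varphi_n)),
$$
where the $\varphi_i$ are smooth with compact support, and $G$ is smooth with all derivatives of polynomial growth. A family in $\mathcal D$ is *bounded* if $G$ is fixed and the $\varphi_i$ range over a bounded subset of $C_0^\infty(\mathbb R)$. All estimates below are uniform on bounded families. Shifts and dilatations act by
$$
F^{h,a}(\mathbf x)=F\big((ax_j+h)_j\big),\qquad F^h=F^{h,1}.
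$$
We put $DF=\partial_hF^{h}|_{h=0}$ and $\widetilde DF=\partial_aF^{0,a}|_{a=1}$. Both belong to $\mathcal D$.

We write $\langle F\rangle_{\sin}$ for the expectation under $\mathrm{Sine}_\beta$ with density one. Then $\langle F^{0,a}\rangle_{\sin}$ is the expectation at density $1/a$, and $\langle DF\rangle_{\sin}=0$. Finally we define
$$
h_t=h_t(\mathbf x)=\frac1\pi\sum_j\frac{vt\,(x_j-j)}{j^2+v^2t^2},\qquad
a_t=a_t(\mathbf x)=1+\frac1\pi\sum_j\frac{2jvt\,(x_j-j)}{(j^2+v^2t^2)^2}.\tag{2.1}
$$
Under (C), $h_t=O(t^\varepsilon)$ and $a_t-1=O(t^{-1+\varepsilon})$ for every $\varepsilon>0$.

**Theorem 2.2** *There are linear functionals $U_\ell:\mathcal D\to\mathbb C$, depending only on $\beta$ and satisfying $U_\ell(F^h)=e^{2\pi i\ell h}U_\ell(F)$, with the following property. For all $\mathbf x\in\mathfrak X$, $F\in\mathcal D$ and $\varepsilon>0$, as $t\to\infty$,*
$$
\mathbb E_{\mathbf x}F(\Xi(t))=\langle F^{0,a_t}\rangle_{\sin}
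+\sum_{\ell\in\mathbb Z:\ 0<\alpha\ell^2<1+\gamma}U_\ell(F)\,\frac{e^{2\pi i\ell h_t}}{t^{2\ell^2/\beta}}
+O(t^{-1-\gamma+\varepsilon}).\tag{2.2}
$$

For gaps there are no oscillating terms. Fix $n$ and put $\nabla X=(X_1-X_0,\dots,X_n-X_{n-1})$. Let $\mathrm{C}\beta\mathrm E_N$ be the circular $\beta$-ensemble of $N$ points on a circle of length $N$.

**Theorem 2.3** *Let $G\in C_b^2(\mathbb R^n)$. For all $\mathbf x\in\mathfrak X$ and $\varepsilon>0$,*
$$
\mathbb E_{\mathbf x}G(\nabla X(t)/a_t)=G_\infty+O(t^{-2+\varepsilon}).
$$
*Here $G_\infty$ is the limit, as $N\to\infty$, of the expectation of $G$ for the $n$ gaps following a uniformly chosen point of $\mathrm{C}\beta\mathrm E_N$.*

The next theorem shows that the first oscillating term in (2.2) does not vanish.

**Theorem 2.4** *For the process started from $x_j=j$,*
$$
\lim_{t\to\infty}t^{2/\beta}\,\mathbb E\,e^{2\pi iX_0(t)}=A_\beta:=\frac{\Gamma(1+2/\beta)}{(2\pi^2\beta)^{2/\beta}} .
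$$
*If $\beta>1$ and $F(\xi)=\xi(\varphi)$, then $U_{\pm1}(F)=A_\beta\int\varphi(y)e^{\mp2\pi iy}dy$.*

Formula (1.3) and the following statements are read off from Theorems 2.2 and 2.4.

**Corollary 2.5** *Let $\mathbf x\in\mathfrak X$ and $F\in\mathcal D$.*

(i) *If $\beta>2$, then $\mathbb E_{\mathbf x}F(\Xi(t))-\langle F\rangle_{\sin}=O(t^{-2/\beta})$. This rate is attained for every $\mathbf x$, since*
$$
\mathbb E_{\mathbf x}\Xi(t)(\varphi)-\int\varphi=\frac{2A_\beta}{t^{2/\beta}}\int\varphi(y)\cos2\pi(y-h_t)\,dy+o(t^{-2/\beta}).
$$

(ii) *If $\mathbf x$ is periodic, the conclusions of* (i) *hold for all $\beta>1$.*

(iii) *If $1\le\beta<2$, then $\mathbb E_{\mathbf x}F(\Xi(t))-\langle F\rangle_{\sin}=(a_t-1)\langle\widetilde DF\rangle_{\sin}+o(1/t)$.*

In (ii) we used that $a_t-1$ is exponentially small, by Poisson summation. For $\mathbb Z\setminus\{0\}$ one has $a_t-1\sim2/(\pi^2\beta t)$. So for $1<\beta<2$ a single vacancy slows the relaxation from $t^{-2/\beta}$ to $1/t$.

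We do not treat $\beta<1$, or displacements growing like a fixed power of $|j|$.

## 3 Periodic Systems and Special Functions

From now on $N$ is the large parameter. An event holds *with high probability* if it fails with probability $O(N^{-p})$ for every $p$. We write $A\prec B$, or $A=O_\prec(B)$, if for every $\varepsilon>0$ we have $|A|\le N^\varepsilon B$ with high probability.

When $\prec$ occurs in both a hypothesis and a conclusion, we mean that for each $\varepsilon$ there is a $\delta$ such that the hypothesis with $N^\delta$ implies the conclusion with $N^\varepsilon$. The variables whose expectations we take have second moments bounded by a power of $N$, so exceptional events can be discarded.

### 3.1 Comparison and rigidity

**Lemma 3.1** *Let $X$ and $X'$ be an $(N,L,b)$-system and an $(N,L',b')$-system with the same noise, and let $u=X'-X$. Then*
$$
\max_{|j|\le N}|u_j(s)|\le C\max_{|j|\le N}|u_j(0)|+s|b'-b| .
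$$
*If $L=L'$ and $b=b'$, then $\max_j|u_j(s)|$ is nonincreasing.*

*Proof.* We have
$$
\frac{du_j}{ds}=b'-b+\sum_{l\ne j}w_{jl}(u_l-u_j),\qquad w_{jl}=\frac{\theta}{(X_l-X_j)(X_l'-X_j')}>0 .
$$
The last assertion is the maximum principle.

For the first we use a form of the monotonicity of gaps [21]. Assume $L'\ge L$. The maximum of $u_j-u_k$ over $j\le k$ is attained and is nonnegative. At a maximizing pair $j<k$ we have $u_l\le u_j$ for $l\le k$, and $u_l\ge u_k$ for $l\ge j$. Also $w_{jl}\ge w_{kl}$ for $l<j$, and $w_{jl}\le w_{kl}$ for $l>k$. Hence each term $w_{jl}(u_l-u_j)-w_{kl}(u_l-u_k)$ is nonpositive, and the maximum does not increase.

Since $u_{j+N}=u_j+L'-L$, this bounds the oscillation of $u$ over a period. The mean of $u$ over a period moves with velocity $b'-b$. ∎

**Lemma 3.2** *For a standard system with $\max_j|X_j(0)-j|\prec1$ we have $\sup_{s\le N}\max_j|X_j(s)-j|\prec1$.*

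*Proof.* By Lemma 3.1 it suffices to treat the stationary system, labeled so that $X_0(0)$ is its first nonnegative point. Its law on the circle is $\mathrm C\beta\mathrm E_N$. With $z_j=e^{2\pi iX_j/N}$, the Morris integral [9, Chapters 3 and 4] gives
$$
\mathbb E\exp\Big\{\pm\sum_{j=1}^N\arg(1-z_j)\Big\}=\prod_{j=0}^{N-1}\frac{\Gamma(1+j\theta)^2}{|\Gamma(1+j\theta+i/2)|^2}\le CN^C .
$$
The number of points in an arc minus its length is $1/\pi$ times the difference of two rotated copies of this sum. Hence $X_j-X_k-(j-k)\prec1$, simultaneously for all $j,k$ and all integer times up to $N$.

By reversibility, an increment of $X_j$ is half the sum of a forward and a backward Brownian increment [15]. This extends the bound to all times. Finally, the mean of $X_j(s)-X_j(0)$ over a period is a Brownian motion with variance $s/N$. ∎

### 3.2 Logarithmic potentials

For an $(N,L,b)$-system and $z=x+iy$ with $y>0$, put
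$$
\Phi_s(z)=\sum_{j=1}^N\log\sin\frac{\pi(X_j(s)-z)}L+\frac{bz}\theta,\qquad
m_s(z)=-\Phi_s'(z)=\sum_{j\in\mathbb Z}\frac1{X_j(s)-z}-\frac b\theta .
$$
Itô's formula and the identity $\cot(p-q)(\cot p-\cot q)=-1-\cot p\cot q$ give
$$
d\Phi=\sum_{j\in\mathbb Z}\frac{dB_j}{X_j-z}-\frac12\Big\{\theta m^2+(1-\theta)m'+\frac{\theta\pi^2N^2}{L^2}-\frac{b^2}\theta\Big\}ds.\tag{3.1}
$$
Suppose $L=aN$ with $1/2\le a\le2$, and $\max_j|X_j-aj|\le\Lambda$ with $\Lambda\ge1$. Integration by parts against the counting function gives
$$
|m(z)+b/\theta-i\pi/a|\le C\Lambda/y,\qquad|m'(z)|\le C\Lambda/y^2.\tag{3.2}
$$

Now let the initial configuration, $L$ and $b$ depend affinely on $\sigma\in[0,1]$, with the noise fixed. A dot denotes $\partial_\sigma$. For each $\sigma$ there is almost surely no collision, so $u_j=\dot X_j$ exists. Lemma 3.1 bounds the difference quotients deterministically. We may therefore differentiate under expectations and stochastic integrals.

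The function $f=\dot\Phi$ is the observable of [3], with additional terms coming from $\dot L$ and $\dot b$. The sequence $e_j=u_j-(\dot L/L)X_j$ is periodic, and
$$
f(z)=\sum_j\frac{e_j}{X_j-z}+z\Big\{\frac{\dot L}L\Big(m+\frac b\theta\Big)+\frac{\dot b}\theta\Big\}.\tag{3.3}
$$
Since $f'=-\dot m$ and $f$ is real on the real axis away from its poles,
$$
f'(z)=\sum_j\frac{u_j}{(X_j-z)^2}+\frac{\dot b}\theta,\qquad
\operatorname{Im}f(z)=\sum_j\frac{y\,u_j}{|X_j-z|^2}+\frac{\dot by}\theta.\tag{3.4}
$$
Differentiating (3.1), we get, with a real constant $C_*$,
$$
df=-\sum_j\frac{u_j\,dB_j}{(X_j-z)^2}+\Big\{\theta mf'+\frac{1-\theta}2f''+C_*\Big\}ds.\tag{3.5}
$$
The function $m$ satisfies (3.5) with $u\equiv1$ and $C_*=0$.

We also have $du_j/ds=\dot b+\theta\sum_{k\ne j}(u_k-u_j)/d_{jk}^2$, where $d_{jk}=X_k-X_j$. For $\eta>0$ put
$$
q_{jk}=\frac{\theta}{d_{jk}^2}-\frac\theta{d_{jk}^2+\eta^2}=\frac{\theta\eta^2}{d_{jk}^2(d_{jk}^2+\eta^2)} .
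$$
By (3.4), the equations for $u$ and $X$ become
$$
\frac{du_j}{ds}=\sum_{k\ne j}q_{jk}(u_k-u_j)+\frac\theta\eta\operatorname{Im}(f-u_jm)(X_j+i\eta),\tag{3.6}
$$
$$
dX_j=dB_j-\Big\{\sum_{k\ne j}q_{jk}d_{jk}+\theta\operatorname{Re}m(X_j+i\eta)\Big\}ds.\tag{3.7}
$$

### 3.3 Jack polynomials

We recall some facts from [16, VI.10] and [20]. For a box $\square=(i,j)$ of a partition $\lambda$, let $c(\square)=\alpha(j-1)-(i-1)$, and let $\mathsf a$ and $\mathsf l$ be its arm and leg lengths. The Jack functions $J_\lambda$ with parameter $\alpha$ are orthogonal, with squared norms
$$
j_\lambda=\prod_{\square\in\lambda}(\alpha\mathsf a+\mathsf l+1)(\alpha\mathsf a+\mathsf l+\alpha).
$$
Products of power sums are also orthogonal, and $p_N$ has squared norm $N\alpha$. If $|\lambda|=N$, the coefficient of $p_N$ in $J_\lambda$ is $\vartheta_\lambda=\prod_{\square\ne(1,1)}c(\square)$. Therefore
$$
p_N=\sum_{|\lambda|=N}\frac{N\alpha\vartheta_\lambda}{j_\lambda}J_\lambda.\tag{3.8}
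$$
The Cauchy identity, with all power sums specialized to $\alpha$, gives
$$
\sum_{|\nu|=k}\frac1{j_\nu}\prod_{\square\in\nu}(\alpha+c(\square))^2=\frac{(\alpha)_k}{k!},\qquad(\alpha)_k=\frac{\Gamma(\alpha+k)}{\Gamma(\alpha)}.\tag{3.9}
$$
In the variables $z_j=e^{2\pi iX_j/N}$, $J_\lambda$ is an eigenfunction of the generator of the standard system [9, Chapter 11]. The eigenvalue is $-2\pi^2E_\lambda/N^2$, where
$$
E_\lambda=\sum_i\lambda_i^2+\theta\sum_j\lambda_j'(N-\lambda_j')\tag{3.10}
$$
and $\lambda'$ is the conjugate partition.

## 4 Proofs of Results

### 4.1 Proof of Proposition 2.1

**Lemma 4.1** *Let $0<\kappa<1$ and $1\le R\le N/100$. Let $X$ and $X'$ be increasing and satisfy (1.1) for $|j|\le N/3$, with the same initial values and Brownian motions for these $j$. Let $T$ be a stopping time before which both satisfy*
$$
|X_j-j|\le\tfrac14R^{1-\kappa}(R+|j|)^\kappa,\qquad j\in\mathbb Z .
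$$
*Then $\mathbb E|X_j(t\wedge T)-X_j'(t\wedge T)|\le CR^2(R/N)^{1-\kappa}$ for $t,|j|\le R$.*

*Proof.* Take $\psi(x)=\chi(x/N)/(R^2+x^2)$, where $\chi$ is a smooth cutoff equal to $1$ on $[-1/10,1/10]$ and supported in $(-1/5,1/5)$. Put
$$
u=X'-X,\qquad Z=X+\sigma u,\qquad S=\sum_j\Big|\int_{X_j}^{X_j'}\psi\Big|=\int_0^1\sum_j|u_j|\psi(Z_j)\,d\sigma .
$$
Only $|j|\le N/3$ contribute to $S$. For these $j$, $u_j$ is continuously differentiable in time, so Itô's formula has no local time term.

Write the difference of the drifts as an integral over $\sigma$, use $\operatorname{sgn}(u_j)u_k\le|u_k|$, and exchange $j$ and $k$. The drift of $S$ is then at most $\int_0^1\sum_j|u_j|\mathcal G_j\,d\sigma$, where
$$
\mathcal G_j=\frac12\psi''(Z_j)+\theta\sum_{k\ne j}\frac{\psi(Z_k)-\psi(Z_j)-(Z_k-Z_j)\psi'(Z_j)}{(Z_k-Z_j)^2}.
$$
Let $R_j=R+|Z_j|$. The terms with $|Z_k-Z_j|\le R_j/2$ contribute $O(R_j^{-3})$, by Taylor's formula. Over the remaining $k$, the hypothesis gives
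$$
\sum\psi(Z_k)\le\frac CR,\qquad\sum\frac1{(Z_k-Z_j)^{2}}\le\frac C{R_j},\qquad\Big|\sum\frac1{Z_k-Z_j}\Big|\le C .
$$
Thus $|\mathcal G_j|\le C/(RR_j^2)$. Separating $|Z_j|\le N/10$ from the rest, we bound the drift by $CR^{-1}\{S+(R/N)^{1-\kappa}\}$. Since $S(0)=0$, Gronwall's inequality gives $\mathbb ES(t\wedge T)\le C(R/N)^{1-\kappa}$. Finally $|u_j|\le CR^2S$ for $|j|\le R$. ∎

*Proof of Proposition 2.1.* Apply Lemma 4.1 to $X^N$ and $X^{2N}$ with $\kappa=1/2$ and $R=N^{1/20}$. By Lemma 3.2 we may take $T>R$ with high probability. Summing over dyadic $N$, we obtain the limit and the bound
$$
\mathbb E\big[|X_j(t)-X_j^N(t)|\wedge1\big]\le CN^{-1/4},\qquad t,|j|\le N^{1/20}.\tag{4.1}
$$
Use (4.1) and Lemma 3.2 with $N$ replaced by a large power of $N+|j|$. This shows that $|X_j(t)-j|\le(N+|j|)^\varepsilon$ outside probability $O((N+|j|)^{-p})$, for all $\varepsilon,p>0$. Hence $\Xi(t)$ is locally finite, and for $F\in\mathcal D$,
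$$
\mathbb E_{\mathbf x}F(\Xi(t))-\mathbb EF(X^N(t))\prec N^{-1/4},\qquad t\le N^{1/20}.\tag{4.2}
$$
For the last assertion, apply Lemma 4.1 to $X^N$ and $X'$ with $R=N^\delta$ and $\delta$ small. Then $\mathbb P(T>t)\to1$, and the bound tends to zero. ∎

### 4.2 Proof of Theorem 2.2

Throughout this subsection $N^{c_0}\le t\le CN^{1/40}$, where $c_0>0$ is arbitrary. We put
$$
\Lambda=N^\delta,\qquad\eta=\Lambda^4,\qquad 0<\delta<c_0/10 .
$$
We write $\langle F\rangle_t$ for the expectation of $F(\Xi(t))$ in the infinite system started from $\mathbb Z$. The function $h\mapsto\langle F^h\rangle_t$ has period one.

Let $\mathbf x$ be the initial configuration of a standard system, with $\max_j|x_j-j|\le\Lambda$. Consider the harmonic function
$$
W(z)=\frac1\pi\sum_j(x_j-j)\operatorname{Im}\frac1{j-z},
$$
and put
$$
h=W(ivt)=h_t,\qquad a=1+\partial_xW(ivt)=a_t,\qquad b=v\,\partial_yW(ivt).
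$$
Then $|h|\le C\Lambda$ and $|a-1|+|b|\le C\Lambda/t$. For $0\le\sigma\le1$ let $a^\sigma=1+\sigma(a-1)$, and let $X^\sigma$ be the $(N,a^\sigma N,\sigma b)$-system with
$$
X^\sigma_j(0)=(1-\sigma)x_j+\sigma(aj+h-bt).
$$
Thus $X^0$ is the given system. If $Y$ is the standard system started from $\mathbb Z$, then
$$
X^1(t)\overset{\rm law}=aY(t/a^2)+h.\tag{4.3}
$$

Fix $\sigma$ and use the notation of Section 3.2. Let $T$ be the first time at which $\max_j|X^\sigma_j-a^\sigma j|$ reaches $C_1\Lambda$. For a suitable $C_1$, Lemmas 3.1 and 3.2 show that $T>t$ with high probability. For a variable $Z$ observed at time $s$ we write
$$
\|Z\|=\mathbb E\big[|Z|^2\mathbf 1(T>s)\big]^{1/2}.
$$
Put $r_k=2^{-k}t$ and $s_k=t-r_k$ for $0\le k\le K$, where $\eta/2\le r_K<\eta$. Define
$$
c_k=\frac{\operatorname{Im}f_{s_k}(ivr_k)}{\operatorname{Im}m_{s_k}(ivr_k)},\qquad c_{-1}=0 .
$$
The following lemma is the key estimate. It says that $u(t)$ is nearly constant near the origin, and that most of this constant is determined long before time $t$.

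**Lemma 4.2** *Uniformly in $\sigma$, for $0\le k\le K$ and $|j|\le\eta/2$,*
$$
\|c_k-c_{k-1}\|\le C\Lambda^6\,\frac{r_k}{t^2},\qquad\|u_j(t)-c_K\|\le\frac{C\Lambda^{14}}{t^2}.
$$

*Proof.* Before $T$, every interval of length $\eta$ contains at most $C\eta$ particles. For $\eta/2\le y\le Ct$, (3.2) gives
$$
|m-i\pi|\le C\Lambda/y,\qquad|m'|\le C\Lambda/y^2.\tag{4.4}
$$
In particular $\operatorname{Im}m\ge3$ and $|m|\le4$ there. We also use $\log t\le\Lambda$.

Let $c(s)=c_k$ on $[s_k,s_{k+1})$, and $c(s)=c_K$ on $[s_K,t]$. Put $\tilde u=u-c$ and $\tilde f=f-cm$. Between the jumps of $c$, the pair $(\tilde u,\tilde f)$ satisfies (3.5) and (3.6). By construction $\operatorname{Im}\tilde f_{s_k}(ivr_k)=0$. Introduce
$$
\rho=\rho(s,z)=t-s+|z|,\qquad\omega(\rho)=\frac{\rho^2}{t(t+\rho)} .
$$
The weight $\omega$ is increasing, and $\omega(\rho)/\rho^2$ is decreasing. Let $M$ be the smallest number such that
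$$
\Big\|\sum_{j:\,|X_j(s)-x|\le\eta}|\tilde u_j(s)|\Big\|\le M\eta\,\omega(\rho(s,x+i\eta)),\qquad\|c_k-c_{k-1}\|\le M\omega(r_k)\tag{4.5}
$$
for all $s\le t$, $x\in\mathbb R$ and $1\le k\le K$. It is finite by Lemma 3.1 and (3.3). Put $P=\Lambda^2+M/\Lambda$. We shall show that $M\le CP$.

*Step 1: the initial data.* We have $e_j(0)=h-bt-(x_j-j)+O(\Lambda^2/t)$. On the disc $|z-ivt|\le vt/2$ we also have $|X_j(0)-j|\le C(\Lambda/t)|j-z|$. So on this disc (3.3) gives
$$
\pi^{-1}\operatorname{Im}f_0(z)=h+(a-1)x+b(y/v-t)-W(z)+O(\Lambda^2/t).
$$
The first three terms form the first order Taylor polynomial of $W$ at $ivt$, and the error is harmonic. Therefore
$$
|c_0|\le C\Lambda^2/t,\qquad|\tilde f_0'(ivt)|\le C\Lambda^2/t^2.\tag{4.6}
$$
Moreover $|\tilde u_j(0)|\le C\Lambda(1+|X_j(0)|/t)$. By (3.3) and (3.4),
$$
|\operatorname{Im}\tilde f_0(z)|\le C\Lambda(1+|z|/t)\quad(y\ge\eta/2),\qquad|\tilde f_0''(z)|\le C\Lambda/t^2\quad(y\ge t/C,\ |z|\le Ct).\tag{4.7}
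$$

*Step 2: the coefficients in (3.5).* Cut the line into intervals of length $\eta$ and use (3.4) and (4.5). For $y\ge\eta/2$ we get
$$
\|\tilde f_s''(z)\|+y\|\tilde f_s'''(z)\|\le CM\int_0^\infty\frac{\omega(\rho+w)}{(y+w)^3}dw\le CM\Lambda\frac{\omega(\rho)}{y^2}.\tag{4.8}
$$
The coefficient of $dB_j$ in $d\tilde f'$ is bounded by $2|\tilde u_j|/|X_j-z|^3$. The coefficient in $d\operatorname{Im}\tilde f$ is bounded by $y$ times this quantity.

The Brownian motions with $X_j-x\in[-L/2,L/2)$ are independent. The $\ell^2$ norm of their coefficients in $d\tilde f'$ has mean square at most
$$
CM^2\eta\int_0^\infty\frac{\omega(\rho+w)^2}{(y+w)^6}dw\le CM^2\eta\,\omega(\rho)^2y^{-5}.
$$
The $\ell^1$ norm of the other coefficients is bounded in $\|\cdot\|$ by $CM\{\omega(\rho)N^{-2}+(tN)^{-1}\}$. This is a smaller contribution when $y\le Ct$. So for $\eta/2\le y\le Ct$ the diffusion coefficients of $\tilde f'$ and $\operatorname{Im}\tilde f$ have norms at most
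$$
CM\Lambda^2\omega(\rho)y^{-5/2}\quad\text{and}\quad CM\Lambda^2\omega(\rho)y^{-3/2}.\tag{4.9}
$$
The *characteristic* ending at $(s,z)$ is the path $s'\mapsto z+iv(s-s')$, $s'\le s$. Along it, the term $\theta mf'$ in (3.5) becomes $\theta(m-i\pi)f'$.

*Step 3: the derivative.* Call $(s,z)$ *central* if $y\ge\eta/2$ and $\rho\le C_2\min(y,t)$, where $C_2$ is a fixed large constant. We claim that at central points
$$
\|\tilde f_s'(z)\|\le CP\rho/t^2.\tag{4.10}
$$
The characteristic starts at height at least $t/C$, within distance $v\rho$ of $ivt$. By (4.6) and (4.7), the initial value of $\tilde f'$ is at most $C\Lambda^2\rho/t^2$. At height $y'$ on the characteristic we have $\omega\le Cy'^2/t^2$. The remaining contributions are as follows.

- The martingale has norm at most $CM\Lambda^3/t^2$, by (4.9).
- The integral of $\theta(m-i\pi)\tilde f''+\frac12(1-\theta)\tilde f'''$ has norm at most $CM\Lambda^3/t^2$, by (4.4) and (4.8).
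- There are at most $C\log t$ jumps $-(c_k-c_{k-1})m'$, each of norm at most $CM\Lambda/t^2$.
- The term $\theta m'\tilde f'$ is absorbed by Gronwall's inequality, since $\int|m'|ds'\le C\Lambda/\eta$.

As $\rho\ge\Lambda^4/2$, this proves (4.10).

For a general point with $\eta/2\le y\le Ct$, integrate (4.8) along the polygon through $z$, $x+i\rho$, $i\rho$ and $i\min(\rho,t)$. The last point is central, and $\rho/t^2\le C\omega(\rho)/y$. We obtain
$$
\|\tilde f_s'(z)\|\le C\Lambda(\Lambda+M)\,\omega(\rho)/y.\tag{4.11}
$$

*Step 4: the imaginary part.* Consider the part of the characteristic ending at $(s,z)$ during a final time interval of length at most $4\rho$. The weight $\omega$ changes along it by a bounded factor. By (4.4), (4.8), (4.9) and (4.11), the increment of $\operatorname{Im}\tilde f$ along it, with the jumps removed, has norm at most
$$
C\Lambda^2(\Lambda+M)\,\omega(\rho)/y\le CP\eta\,\omega(\rho)/y.\tag{4.12}
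$$
Apply this to the characteristic from $(s_{k-1},ivr_{k-1})$ to $(s_k,ivr_k)$. For $k\ge1$ it gives
$$
\|c_k-c_{k-1}\|\le CP\eta\,r_k/t^2\le CP\omega(r_k).\tag{4.13}
$$
We next show that
$$
\|\operatorname{Im}\tilde f_s(z)\|\le CP\omega(\rho),\qquad\eta/2\le y\le2\eta.\tag{4.14}
$$
If $2\rho>t$, follow the characteristic from time $0$ and use (4.7), (4.12) and (4.13).

Otherwise choose $k$ with $2\rho\le r_k<4\rho$. At time $s_k$, the characteristic is joined to $ivr_k$ by a segment of central points of length at most $C\rho$. By (4.10), $\operatorname{Im}\tilde f_{s_k}$ has norm at most $CP\omega(\rho)$ on this segment. From $s_k$ to $s$ use (4.12). The jumps add at most $CP\sum_{l>k}\omega(r_l)\le CP\omega(\rho)$.

*Step 5: back to the particles.* Fix $x$ and a large constant $Q$, and put
$$
\psi(x')=\Big\{1+\frac{(x'-x)^2}{Q^2\eta^2}\Big\}^{-2},\qquad
S=\sum_j\psi_j|\tilde u_j|,\qquad V=\sum_j\psi_j|\operatorname{Im}\tilde f(X_j+i\eta)| .
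$$
Here a subscript $j$ on $\psi$ or its derivatives means evaluation at $X_j$. Use (3.6), (3.7), the inequality $\operatorname{sgn}(\tilde u_j)\tilde u_k\le|\tilde u_k|$ and the symmetry of $q$. The drift of $S$ is then at most $\theta V/\eta+\sum_j|\tilde u_j|\mathcal H_j$, where
$$
\mathcal H_j=\sum_{k\ne j}q_{jk}(\psi_k-\psi_j-d_{jk}\psi_j')+\frac12\psi_j''-\theta\psi_j'\operatorname{Re}m-\frac\theta\eta\psi_j\operatorname{Im}m
$$
and $m=m(X_j+i\eta)$. The singularity of $q_{jk}$ at $d_{jk}=0$ is now cancelled by the Taylor remainder.

For $|d_{jk}|\le Q\eta$ use $\sum_kq_{jk}d_{jk}^2\le C\eta$. For $|d_{jk}|>Q\eta$ use $q_{jk}\le\theta\eta^2d_{jk}^{-4}$, which decays at the same rate as $\psi$. These two parts of the sum are at most $C\psi_j/(Q^2\eta)$ and $C\psi_j/(Q^3\eta)$. The next two terms of $\mathcal H_j$ are at most $C\psi_j/(Q\eta)$. Since $\theta\operatorname{Im}m\ge3/2$, we can fix $Q$ so that $\mathcal H_j\le-\psi_j/\eta$.

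The diffusion coefficient of $S$ is at most $CS/\eta$. Itô's formula for $S^2$ therefore gives, between jumps and in integrated form,
$$
\frac d{ds}\|S\|\le-\frac1{2\eta}\|S\|+\frac\theta\eta\|V\|.\tag{4.15}
$$
Write $\omega_s=\omega(\rho(s,x+i\eta))$. The mean value property of $\operatorname{Im}\tilde f$ on discs of radius $\eta/2$, together with (4.14), gives $\|V_s\|\le CP\eta\,\omega_s$. Step 1 gives $S_0\le CP\eta\,\omega_0$. By (4.13), the jump of $S$ at $s_k$ has norm at most $CP\eta\,\omega_{s_k}$.

The jump times are at least $\eta/2$ apart, and $\omega_{s'}\le\omega_s\{1+(s-s')/\eta\}^2$ for $s'\le s$. Hence (4.15) yields $\|S_s\|\le CP\eta\,\omega_s$.

Together with (4.13), this proves $M\le C(\Lambda^2+M/\Lambda)$. For large $N$ it follows that $M,P\le C\Lambda^2$. The first assertion of the lemma is now (4.6) and (4.13). The second is (4.5) with $s=t$ and $x=0$. ∎

For $0\le g\le1$ consider the following statement.

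**(H$_g$)** For every $F\in\mathcal D$, every $c_0>0$ and all standard systems with $\max_j|X_j(0)-j|\prec1$,
$$
\mathbb EF(X(t))-\langle F\rangle_{\sin}\prec t^{-g}.
$$

Lemma 3.2 implies (H$_0$). By (4.2), (H$_g$) also gives $\langle F^h\rangle_t-\langle F\rangle_{\sin}\prec t^{-g}$, uniformly in $h$.

**Lemma 4.3** *Assume* (H$_g$). *For $F\in\mathcal D$ and a standard system started from $\mathbf x$ with $\max_j|x_j-j|\prec1$,*
$$
\mathbb EF(X(t))=\langle F^{h_t,a_t}\rangle_{t/a_t^2}+O_\prec(t^{-1-g}).
$$

*Proof.* On $\{T>t\}$, only labels $|j|\le C\Lambda$ influence $F(X^\sigma(t))$, and $\sum_j|\partial_jF|\le\Lambda^C$. Note that $\sum_j\partial_jF=DF$. Since $\delta$ is arbitrary, Lemma 4.2 gives
$$
\begin{aligned}
\partial_\sigma\mathbb EF(X^\sigma(t))&=\mathbb E\sum_j\partial_jF(X^\sigma(t))\,u_j(t)\\
&=\sum_{k=0}^K\mathbb E\Big[\mathbf 1(T>s_k)(c_k-c_{k-1})\,\mathbb E\big[DF(X^\sigma(t))\,\big|\,\mathcal F_{s_k}\big]\Big]+O_\prec(t^{-2}),
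\end{aligned}
$$
where $(\mathcal F_s)$ is the Brownian filtration.

On $\{T>s_k\}$, rescaling and removing the drift turn the process after time $s_k$ into a standard system with initial displacements $O(\Lambda)$. The dilated observable $(DF)^{0,a^\sigma}$ has $\mathrm{Sine}_\beta$ expectation zero. So by (H$_g$) the conditional expectation is $O_\prec(r_k^{-g})$. When $r_k$ is below an arbitrarily small power of $N$, we use the trivial bound $O_\prec(1)$ instead.

The sum over $k$ is therefore $\prec\sum_kr_k^{1-g}/t^2\prec t^{-1-g}$. Integrate over $\sigma$, and use (4.3) and (4.2). ∎

We shall apply this lemma to $Y$ at an intermediate time, chosen so that the rescaled remaining time is deterministic. Let $t/4\le r\le t/2$, and put
$$
h(s)=h_{t-s}(Y(s)),\qquad a(s)=a_{t-s}(Y(s)).
$$
Let $\tau$ be the first time at which either $t-s=r\,a(s)^2$ or $\max_j|Y_j(s)-j|=\Lambda$. For $s\le\tau$ we have $|a(s)-1|\le C\Lambda/t$ and $t-s\ge r-C\Lambda$. With high probability $t-\tau=r\,a(\tau)^2$.

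**Lemma 4.4** *Uniformly in $\ell\in\mathbb Z$,*
$$
\mathbb E\,e^{2\pi i\ell h(\tau)}=(r/t)^{\alpha\ell^2}+O(\ell^2\Lambda^2/t),\qquad\mathbb E\,a(\tau)=1+O(\Lambda^2/t^2).
$$

*Proof.* Let $z_s=iv(t-s)$ and
$$
\phi_s(z)=\Phi_s(z)-\Phi_0(z)=\sum_j\log\frac{Y_j(s)-z}{j-z}.
$$
Expanding the logarithm, we get for $s\le\tau$
$$
h(s)=\pi^{-1}\operatorname{Im}\phi_s(z_s)+O(\Lambda^2/t),\qquad a(s)=1+\pi^{-1}\operatorname{Im}\phi_s'(z_s)+O(\Lambda^2/t^2).
$$
We have $m=i\pi-\phi'+O(e^{-2\pi y})$. By (3.1) and (3.2), at heights of order $t$ the drift of $\phi$ is $iv\phi'$ plus a holomorphic error $O(\Lambda^2/t^2)$. Thus $\phi_s(z_s)$ has drift $O(\Lambda^2/t^2)$, and $\phi_s'(z_s)$ has drift $O(\Lambda^2/t^3)$. Optional stopping gives the second formula.

With $y=v(t-s)$, the process $H_s=\pi^{-1}\operatorname{Im}\phi_s(z_s)$ has quadratic variation rate
$$
\frac1{\pi^2}\int_{\mathbb R}\frac{y^2\,dx}{(x^2+y^2)^2}+O(\Lambda/t^2)=\frac\alpha{2\pi^2(t-s)}+O(\Lambda/t^2).
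$$
The periodicity of the noise only contributes $O(t/N^2)$ here.

The first formula is trivial if $\ell^2\Lambda^2>t$. Otherwise the process
$$
e^{2\pi i\ell H_s}\{r/(t-s)\}^{\alpha\ell^2},\qquad s\le\tau,
$$
is bounded and has drift $O(\ell^2\Lambda^2/t^2)$. It starts at $(r/t)^{\alpha\ell^2}$. At time $\tau$ its second factor is $1+O(\ell^2\Lambda/t)$ with high probability. Optional stopping completes the proof. ∎

*Proof of Theorem 2.2.* Assume (H$_g$). We first treat the process started from $\mathbb Z$. Given a large $t$, choose a power of two with $t^{40}\le N<2t^{40}$, so that $\prec$ hides only a factor $t^\varepsilon$.

Write $h=h(\tau)$ and $a=a(\tau)$. By (4.2), the strong Markov property of $Y$ and Lemma 4.3,
$$
\langle F\rangle_t=\mathbb E\langle F^{h,a}\rangle_r+O_\prec(t^{-1-g}).
$$
Taylor's formula and (H$_g$) give
$$
\begin{aligned}
\langle F^{h,a}\rangle_r&=\langle F^h\rangle_r+(a-1)\big\langle(\widetilde DF)^h-h(DF)^h\big\rangle_r+O_\prec(t^{-2})\\
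&=\langle F^h\rangle_r+(a-1)\langle\widetilde DF\rangle_{\sin}+O_\prec(t^{-1-g}).
\end{aligned}
$$
By Lemma 4.4 the middle term has expectation $O_\prec(t^{-2})$. Hence
$$
\langle F\rangle_t=\mathbb E\langle F^h\rangle_r+O_\prec(t^{-1-g}).\tag{4.16}
$$

Introduce the Fourier coefficients
$$
I_\ell(t)=\int_0^1e^{-2\pi i\ell y}\langle F^y\rangle_t\,dy .
$$
Applying (4.16) to $F^y$, we get $I_\ell(t)=I_\ell(r)\,\mathbb Ee^{2\pi i\ell h}+O_\prec(t^{-1-g})$. Replacing $F$ by $D^2F$ multiplies $I_\ell$ by $-4\pi^2\ell^2$, so (H$_g$) gives $\ell^2I_\ell(r)\prec t^{-g}$. By Lemma 4.4 we may therefore replace $\mathbb Ee^{2\pi i\ell h}$ by $(r/t)^{\alpha\ell^2}$. Using the result for both $F$ and $D^2F$, we arrive at
$$
\big|I_\ell(t)-(r/t)^{\alpha\ell^2}I_\ell(r)\big|\le\frac{C\,t^{-1-g+\varepsilon}}{1+\ell^2},\qquad t/4\le r\le t/2.\tag{4.17}
$$

Suppose $\alpha\ell^2<1+g$. Summing (4.17) along times whose successive ratios lie in $[2,4]$ shows that $t^{\alpha\ell^2}I_\ell(t)$ has a limit $U_\ell(F)$, and that
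$$
I_\ell(t)=U_\ell(F)t^{-\alpha\ell^2}+O(t^{-1-g+\varepsilon}).
$$
The functional $U_\ell$ is linear, is bounded on bounded families, and satisfies $U_\ell(F^h)=e^{2\pi i\ell h}U_\ell(F)$.

Suppose instead $\alpha\ell^2\ge1+g$. Iterating (4.17) with $r=t/2$ down to bounded times gives $|I_\ell(t)|\le Ct^{-1-g+\varepsilon}/\ell^2$. Summing the Fourier series, we obtain, uniformly in $h\in\mathbb R$,
$$
\langle F^h\rangle_t=\sum_{\alpha\ell^2<1+g}U_\ell(F)e^{2\pi i\ell h}t^{-\alpha\ell^2}+O(t^{-1-g+\varepsilon}).\tag{4.18}
$$

Now insert (4.18) in Lemma 4.3. We have $F^{h,a}=(F^{0,a})^{h/a}$. Also $U_\ell(F^{0,a})=U_\ell(F)+O(|a-1|)$, because $a\,\partial_aF^{0,a}=(\widetilde DF)^{0,a}$. So for every standard system with $\max_j|x_j-j|\prec1$,
$$
\mathbb EF(X(t))=U_0(F^{0,a_t})+\sum_{0<\alpha\ell^2<1+g}U_\ell(F)e^{2\pi i\ell h_t}t^{-\alpha\ell^2}+O_\prec(t^{-1-g}).\tag{4.19}
$$

Since (H$_0$) is true, (4.19) holds with $g=0$. Apply it to the stationary system with $t=N^{1/40}$. It shows that the $\mathrm C\beta\mathrm E_N$ expectation of $F$ tends to $U_0(F)$. The same statement for $|F|^2$ gives uniform integrability. As $\mathrm C\beta\mathrm E_N$ converges in law to $\mathrm{Sine}_\beta$ [13, 17], we conclude that $U_0(F)=\langle F\rangle_{\sin}$.

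Thus (4.19) with $g=0$ implies (H$_\gamma$), and so (4.19) holds with $g=\gamma$. For $\mathbf x\in\mathfrak X$, apply it to $X^N$ with $t^{40}\le N<2t^{40}$. Periodization changes $h_t$ and $a_t$ by $O_\prec(t/N)$, and (4.2) gives (2.2). ∎

### 4.3 Proof of Theorem 2.3

The constant $c_K$ cancels in differences of particles. Lemma 4.2, integrated over $\sigma$, therefore gives
$$
\mathbb E|\nabla X^0(t)-\nabla X^1(t)|\prec t^{-2}.\tag{4.20}
$$
Let $G_t$ be the expectation of $G(\nabla X(t))$ for the infinite system started from $\mathbb Z$. By (4.20), (4.3) and (4.1),
$$
\mathbb E_{\mathbf x}G(\nabla X(t)/a_t)=G_{t/a_t^2}+O_\prec(t^{-2}).\tag{4.21}
$$
This holds for standard systems with displacements $O_\prec(1)$, and hence for $\mathbf x\in\mathfrak X$.

Next apply (4.20) to $Y$ restarted at time $\tau$. With $Y'$ an independent copy of $Y$,
$$
G_t=\mathbb EG\big(a(\tau)\nabla Y'(r)\big)+O_\prec(t^{-2})=G_r+O_\prec(t^{-2}),\qquad t/4\le r\le t/2 .
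$$
The second equality follows from Taylor's formula and Lemma 4.4. Hence $G_t$ converges, with error $O(t^{-2+\varepsilon})$.

To identify the limit, start a standard system from $\mathrm C\beta\mathrm E_N$, rotated so that a uniformly chosen point is at the origin and has label $0$. The law of its gaps does not depend on time. Now use (4.21) with $t=N^{1/40}$ and let $N\to\infty$. ∎

### 4.4 Proof of Theorem 2.4

For the standard system $Y$ started from $\mathbb Z$, the variables $z_j(0)$ are the $N$-th roots of unity. There $p_n=0$ for $0<n<N$, and $p_N=N$. So $J_\lambda(z(0))=N\vartheta_\lambda$ when $|\lambda|=N$. Since all the $Y_j(t)-j$ have the same law, (3.8) gives the exact formula
$$
\mathbb E\,e^{2\pi iY_0(t)}=\sum_{|\lambda|=N}w_\lambda\,e^{-2\pi^2tE_\lambda/N^2},\qquad w_\lambda=\frac{N\alpha\vartheta_\lambda^2}{j_\lambda}.\tag{4.22}
$$
The weights are nonnegative, and taking $t=0$ shows that they sum to one.

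Let $n=N-k$ be the length of the first column of $\lambda$, and let $\nu$ be the partition of $k$ formed by the other columns. Fix a small $\delta>0$. By (3.10), $E_\lambda\ge\theta Nk$. So the terms with $k\ge\delta N$ contribute at most $e^{-2\pi^2\theta\delta t}$.

For $k<\delta N$, every partition $\nu$ of $k$ occurs, and
$$
E_\lambda=2\theta Nk\,(1+O(\delta))+O(N),\qquad
\vartheta_\lambda^2=\{(n-1)!\}^2\prod_{\square\in\nu}(\alpha+c(\square))^2,
$$
$$
j_\lambda=j_\nu\prod_{i=1}^n(\alpha\nu_i+n-i+1)(\alpha\nu_i+n-i+\alpha)=j_\nu\,n!\,(\alpha)_n\,(1+O(\delta)).
$$
By (3.9), for large $N$ the total weight of the partitions with a given $k$ is
$$
\Gamma(1+\alpha)\,N^{-\alpha}\frac{(\alpha)_k}{k!}\,(1+O(\delta)).
$$
Letting $N\to\infty$ in (4.22), we obtain
$$
\mathbb E\,e^{2\pi iX_0(t)}=(1+O(\delta))\,\Gamma(1+\alpha)\int_0^\delta\frac{y^{\alpha-1}}{\Gamma(\alpha)}e^{-4\pi^2\theta ty(1+O(\delta))}dy+O(e^{-2\pi^2\theta\delta t}),
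$$
with constants independent of $t$ and $\delta$. Multiply by $t^\alpha$, let $t\to\infty$, and then let $\delta\to0$. The limit is $\Gamma(1+\alpha)(4\pi^2\theta)^{-\alpha}=A_\beta$.

Finally let $F(\xi)=\xi(\varphi)$. Then $\langle F^y\rangle_t=\mathbb E\sum_j\varphi(X_0(t)+j+y)$, so
$$
I_{\pm1}(t)=\mathbb E\,e^{\pm2\pi iX_0(t)}\int\varphi(y)e^{\mp2\pi iy}dy .
$$
If $\beta>1$, then $\alpha<1+\gamma$, so $U_{\pm1}(F)=\lim_{t\to\infty}t^\alpha I_{\pm1}(t)$, which has the stated value. ∎
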